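\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\cal}{\mathcal}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Shrinking solitons and the Hitchin--Thorpe inequality]
{On Compact Shrinking Ricci Solitons That Violate the Hitchin--Thorpe Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\CP^2\# n\overline{\CP}{}^2$ carries a gradient shrinking Ricci soliton for every $n$ outside a set of density zero. For $n\ge 10$ these manifolds violate the Hitchin--Thorpe inequality, so the solitons are neither Einstein nor K\"ahler. This gives a negative answer to the question of H.-D. Cao whether that inequality holds for compact shrinking solitons. It also answers, in dimension four, the question of Tian and Cao on the existence of compact solitons that are neither Einstein nor K\"ahler.
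\end{abstract}

\maketitle

\section{The results}

A complete Riemannian manifold $(M,g)$ with a smooth function $f$ is a {\it gradient shrinking Ricci soliton} if, after scaling,
\begin{equation}\label{sol}
\Ric+\nabla^2f=\tfrac12 g.
\end{equation}
These spaces model the singularities of the Ricci flow. They are classified in dimensions two and three, and a central problem is to understand them in dimension four.

Much is known under additional hypotheses. Cao and Chen \cite{CC} proved that a Bach-flat four-dimensional shrinking soliton is Einstein or locally conformally flat. Compact K\"ahler shrinking solitons of real dimension four live on del Pezzo surfaces, and the non-Einstein ones are those of Koiso \cite{Koi}, Cao \cite{Cao96} and Wang--Zhu \cite{WZ}. Recently Ozuch \cite{Oz}, Li--Sun \cite{LS}, Broder--Lafuente \cite{BL} and Chu--Stern \cite{CS} found infinitely many positive Einstein four-manifolds. Tian and Cao asked whether there is a compact soliton that is non-Einstein, nowhere locally K\"ahler and locally irreducible (see \cite[Question 9.1]{Der}). Buttsworth and Wood \cite{BW} have given an example in dimension eight.

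In dimension four, to our knowledge, every compact example found so far is Einstein or K\"ahler. All of them therefore satisfy the Hitchin--Thorpe inequality
\begin{equation}\label{HT}
2\chi(M)\ge 3|\tau(M)|,
\end{equation}
where $\tau(M)$ is the signature. Cao \cite{Cao10} asked whether \eqref{HT} holds for every compact four-dimensional shrinking soliton. This has been proved under upper bounds on the diameter \cite{FG}, on $\int R^2$ \cite{Ma}, or on the oscillation of $f$ \cite{CRZ}. Our main result shows that it is false in general.

\begin{theorem}\label{main}
There are constants $k_0$ and $c>0$ with the following property. Let $k\ge k_0$ be an integer such that
\begin{equation}\label{nonres}
|k-l(l+1)|\ge k^{2/5}\qquad\text{for all integers } l\ge0 .
\end{equation}
Then $M_k=\CP^2\#(k+1)\overline{\CP}{}^2$ carries a smooth solution $(g,f)$ of \eqref{sol}. Its diameter is at least $c\sqrt k$, and the maximum of its scalar curvature is at least $ck$.
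\end{theorem}

Condition \eqref{nonres} holds for a set of integers of density one, which contains all perfect squares. Since $2\chi(M_k)-3|\tau(M_k)|=8-k$, we obtain:

\begin{corollary}\label{cor}
There are infinitely many closed simply connected four-manifolds that carry a gradient shrinking Ricci soliton and violate \eqref{HT}. They admit no Einstein metric. The solitons are nowhere locally K\"ahler, locally irreducible, and not Bach-flat.
\end{corollary}

The idea of the proof is as follows. A K\"ahler soliton on the weighted projective plane $\mathbb P(1,1,k)$ is, for large $k$, very close to the Gaussian soliton on $\R^4/\mathbb Z_k$ until a distance about $2\sqrt k$. There the short Hopf circle closes up in a family of cigars. We want to replace the orbifold point by a small Gibbons--Hawking space. This is obstructed, because such a space is static under the Ricci flow and does not shrink. We therefore take $k+1$ centres, at the vertices of a regular polygon, and place one further centre {\it of the opposite orientation} in the middle. The result is Ricci-flat only up to an error of order $1/k$, and this error makes the polygon shrink. For one size of the polygon it shrinks at exactly the self-similar rate. The linear analysis, uniform in $k$, is in Section 4, and the size is determined in Section 5.

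\begin{remark}
The obstruction to inserting a Ricci-flat bubble is due to Biquard \cite{Biq} for Einstein metrics and to Deruelle--Ozuch \cite{DO} for solitons. The boundary integral \eqref{flux} is essentially the renormalized volume of Biquard--Hein \cite{BH}. Brendle and Kapouleas \cite{BK} used the interaction of oppositely oriented bubbles to drive a Ricci flow. Gluing at the poles of a collapsed Gibbons--Hawking metric appears in Foscolo \cite{Fos}. Solitons on $\mathbb P(1,1,k)$ are due to Feldman--Ilmanen--Knopf \cite{FIK}. Condition \eqref{nonres} avoids a resonance of the kind met by Malchiodi--Montenegro \cite{MM}. We do not treat the remaining values of $k$, and we do not compute $k_0$.
\end{remark}

\section{Preliminaries}

Throughout, $k$ is a large integer, $m=1/k$ and $n=k+1$. Constants $C,c>0$ are independent of $k$ and of the parameter $t\in[1,9]$ introduced in Section 3. We write $A\prec B$, or $A=O_\prec(B)$, if for every $\delta>0$ we have $|A|\le C_\delta k^\delta B$. Thus powers of $\log k$ may be ignored.

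First we recall DeTurck's form of the soliton equation. Fix a metric $g_0$ and a vector field $X_0$. For $g=g_0+h$ put $W^a=-g^{ij}(\Gamma^a_{ij}(g)-\Gamma^a_{ij}(g_0))$, and for a vector field $Y$ put
$$\Phi(h,Y)=-2\Ric(g)+g-L_{X_0+Y+W}\,g ,$$
where $L$ is the Lie derivative. A zero of $\Phi$ is a shrinking Ricci soliton. On a closed manifold it satisfies \eqref{sol} for some $f$, by Perelman \cite{P}. So we never need to show that $W$ or $Y$ vanishes. We have
\begin{equation}\label{exp}
\Phi(h,Y)=\Phi_0+\cal Lh-L_Yg_0+Q(h,Y),\qquad \cal Lh=\Delta_Lh-L_{X_0}h+h .
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian. The remainder $Q$ is the sum of $-L_Yh$ and of terms $h*\nabla^2h$, $\nabla h*\nabla h$, $\Rm*h*h$, with coefficients depending smoothly on $h$. Where $(g_0,X_0=\nabla f)$ satisfies \eqref{sol}, we have the standard identities
\begin{equation}\label{ids}
\begin{gathered}
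\cal L=\Delta_f+2\Rm,\qquad \cal L\Ric=\Ric,\qquad \Delta_f\nabla f=-\tfrac12\nabla f,\\
\cal L(L_Ug_0)=L_{U'}g_0,\qquad U'=\Delta_fU+\tfrac12U,
\end{gathered}
\end{equation}
where $\Delta_f=\Delta-\nabla_{\nabla f}$.

Next we consider circle bundles over open subsets of $\R^3$, with fibre coordinate $\theta$ of period $2\pi m$ and connection form $\eta$, and metrics
\begin{equation}\label{ans}
V\,dx^2+V^{-1}\eta^2,\qquad d\eta=-*dH ,
\end{equation}
where $H$ is harmonic. We always divide the volume form by $2\pi m$, so that it becomes $V\,d^3x$. On $\theta$-invariant functions $\Delta=V^{-1}\Delta_0$, with $\Delta_0$ the flat Laplacian. If $V$ is also harmonic, then in the frame $e^0=V^{-1/2}\eta$, $e^i=V^{1/2}dx^i$,
\begin{equation}\label{ric}
\begin{gathered}
2V^3R_{00}=|\nabla H|^2-|\nabla V|^2,\qquad V^3R_{0i}=\pm(\nabla V\times\nabla H)_i,\\
2V^3(R_{ij}+R_{00}\delta_{ij})=H_iH_j-V_iV_j .
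\end{gathered}
\end{equation}
So $V^3\Ric$ is bilinear in $\nabla(V+H)$ and $\nabla(V-H)$. Suppose that near a point $x_j$ the functions $V$ and $\pm H$ both differ from $m/(2|x-x_j|)$ by smooth functions. Then the metric extends smoothly over one added point, and the sign gives the orientation of the circle action there.

When $V=H$ we have a hyperk\"ahler Gibbons--Hawking metric \cite{GH}, with parallel forms $\omega_i=\eta\wedge dx^i+V*dx^i$. Let a $\theta$-invariant trace-free symmetric tensor $h$ act on forms as a derivation. Then $h\cdot\omega_i$ is anti-self-dual, so
$$h\cdot\omega_i=\eta\wedge u_i-V*u_i$$
for one-forms $u=(u_1,u_2,u_3)$ on $\R^3$, and $|u|$ is a fixed multiple of $|h|$. Under this correspondence $-\Delta_L$ is the Hodge Laplacian. Since
$$d(h\cdot\omega_i)=-\eta\wedge du_i-V^{-1}\div(V^2u_i)\,d^3x,$$
the quadratic form of $-\Delta_L$ is a fixed positive multiple of
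\begin{equation}\label{energy}
\cal E(u)=\sum_i\int\Big(|du_i|^2+V^{-4}\big(\div(V^2u_i)\big)^2\Big)d^3x .
\end{equation}
If $\Delta_0F=2V$, then $\Delta F=2$. Hence
\begin{equation}\label{Theta}
\Theta=\nabla^2F-\tfrac12g
\end{equation}
is trace-free and divergence-free, and $\Delta_L\Theta=0$. From $\Theta\cdot\omega_i=d(\iota_{\nabla F}\omega_i)-\omega_i$ we see that $\Theta$ corresponds to $u^\Theta_i=d(V^{-1}\partial_iF-x^i)$.

Finally we describe the outer part of the solitons. Let $\eta_\infty$ be the invariant connection over $\mathbb S^2$ with $d\eta_\infty=\frac12\mathrm{vol}_{\mathbb S^2}$; the bundle has degree $k$. Put
\begin{equation}\label{cap}
\bar g=\frac{d\mu^2}{\varphi}+\varphi\,\eta_\infty^2+\frac\mu2\,g_{\mathbb S^2},\qquad
\varphi=2\mu-\frac{2b^2}{\mu}e^{-s},\qquad f=\frac\mu2,
\end{equation}
where $b=2k+4$, $s=(b-\mu)/2$ and $\frac12\le\mu\le b$. This is Calabi's K\"ahler ansatz, for which \eqref{sol} reads $\varphi'+\varphi/\mu-\varphi/2=4-\mu$. Our $\varphi$ solves this equation. It is positive on $[\frac12,b)$, and $\varphi(b)=0$, $\varphi'(b)=-2k$. So $\bar g$ is a soliton that closes up smoothly along a two-sphere at $s=0$. The choice $\varphi=2\mu$ gives the Gaussian soliton on $\R^4/\mathbb Z_k$, with radius $r=\sqrt{2\mu}$.

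Let $g_v$ and $g_h$ be the parts of $\bar g$ tangent and orthogonal to the discs over the points of $\mathbb S^2$. Then
\begin{equation}\label{capric}
\Ric=\frac{b^2}{4\mu}\Big(1-\frac2\mu\Big)e^{-s}g_v+\frac{b^2}{2\mu^2}e^{-s}g_h .
\end{equation}
For $s\le b/4$ the discs have curvature $K=-\varphi''/2=\frac{b^2}{4\mu}e^{-s}+O(e^{-s})$. All other components of the curvature tensor are $O(e^{-s})$ there.

\section{The approximate soliton}

Let $x_1,\dots,x_n$ be the vertices of a regular polygon inscribed in a unit circle centred at $x_0=0\in\R^3$. Let $G\subset O(3)$ be its full symmetry group. Fix a smooth function $\chi\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$v_j=\frac m{2|x-x_j|},\qquad V_*=\sum_{j=1}^nv_j,\qquad H=V_*-v_0,\qquad V=H+2\chi(4|x|)v_0,$$
and let $\tilde g$ be the metric \eqref{ans}. It is smooth. On $|x|\ge\frac12$ it equals the Gibbons--Hawking metric $g_H$ with potential $H$. Near the origin $V=V_*+v_0$, so $x_0$ is oriented oppositely to the other centres.

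At infinity $H=1/(2|x|)+O(|x|^{-3})$. In radial gauge $\eta-\eta_\infty=O(|x|^{-3})$. So $\tilde g$ approaches the cone $\R^4/\mathbb Z_k$ at the rate $|x|^{-2}$. For $t\in[1,9]$ set
$$\ep^2=t/k,\qquad \mu=\ep^2|x|=r^2/2 .$$
Define $g_0=\ep^2\tilde g$ on $r\le1$ and $g_0=\bar g$ on $r\ge2$, and interpolate with $\chi(r)$. Define $X_0$ to be the horizontal lift of $(1-\chi(|x|/2))\,x\cdot\partial_x$ on $r\le 1$ and $\nabla f$ on $r\ge2$, and interpolate in the same way. This gives a closed manifold $M$.

\begin{lemma}\label{top}
$M$ is diffeomorphic to $M_k$.
\end{lemma}

\begin{proof}
The orbit space of the circle action is a closed ball. The action is free outside the sphere $s=0$, which lies over the boundary, and $k+2$ isolated fixed points. Such a manifold is determined by the signs of these points. Start with $\mathbb S^4$ and the rotation fixing a two-sphere. The circle acts on $\CP^2$ fixing a line and a point. An equivariant connected sum with $\CP^2$ or $\overline{\CP}{}^2$, performed at a point of the fixed sphere, adds one isolated fixed point of the corresponding sign. In our case $k+1$ signs agree and one is opposite.
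\end{proof}

A tensor is called {\it invariant} if it is independent of $\theta$ and unchanged by $x\mapsto Ax$, $\eta\mapsto(\det A)\eta$ for all $A\in G$. These substitutions come from isometries of all our metrics. {\it From now on all tensors are invariant.} For a trace-free tensor this means that the matrix $u$ satisfies $u(Ax)=Au(x)A^t$. Tensors on two bundles of the form \eqref{ans} are identified through their components in the coframe $(dx,\eta)$. Near a common centre of the same sign the two connections differ by a smooth one-form on $\R^3$, so this identification is smooth there.

Let $q(x)=\min_{1\le j\le n}|x-x_j|$ and $\la x\ra=1+|x|$, and put
$$\rho=(\log k)^{-1}\min\{m+q,\ m+|x|,\ \la x\ra^{1/2}\}.$$
We have $c\le V_*\le C\log k+Cm/q$ on $|x|\le3$, and $|\nabla V_*|\le V_*/q$ everywhere. The curvature of $\tilde g$ satisfies $|\nabla^j\Rm|\le C_j\rho^{-2-j}$. Let $\cal T$ be the tube of radius $\frac14$ around the unit circle. Integrating over the balls $q\le m$ and over dyadic tubes gives
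\begin{equation}\label{ints}
\begin{gathered}
\int_{|y|\le3}\frac{V_*}{\rho^{2}}\,d^3y\prec1,\qquad \int_{|y|\le3}\frac{V_*}{\rho^{3}}\,d^3y\prec k,\\
\int_{|y|\le3}\frac{V_*\,d^3y}{\rho^{2}|x-y|}\prec1,\qquad \int_{\cal T}\frac{V_*\,d^3y}{\rho^{3}|x-y|}\prec k .
\end{gathered}
\end{equation}

We use two kinds of local norm. The symbol $[T]_j$ denotes the scale-invariant $C^{j,1/2}$ norm of $T$ on a ball of radius $\rho$ for the metric $\ep^{-2}g_0$. The symbol $[T]'_j$ denotes the same norm on a ball of radius $k^{-1/2}$ for the metric $g_0$; it is used on $r\ge3$. The balls are pulled back by the exponential map. Hence the collapse of the circle plays no role, and Schauder estimates hold uniformly. We use the same symbols on the model spaces below.

A {\it source} is a pair $E=(E_c,E_o)$ of symmetric two-tensors, supported in $r\le4$ and $r\ge3$ respectively. Its norm is
$$\|E\|=\sup\ \la x\ra\rho^2[E_c]_1+k^{29/10}\sup\frac{[E_o]'_1}{1+ke^{-s/2}} .$$
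A single tensor is regarded as a source by means of a fixed partition of unity in $r$. We let $\|(h,Y)\|$ be the least $N$ such that the following hold. On $r\le5$,
$$[\ep^{-2}h]_3\le N/\la x\ra,\qquad Y=aX_0\ \text{ for a constant } |a|\le N/k .$$
On $r\ge3$,
\begin{gather*}
[h]'_3\le \frac Nk,\qquad [\nabla h]'_2\le\frac Nk\Big(\frac1r+\sqrt k\,e^{-s/2}\Big),\qquad [Y]'_2\le\frac{Nr}k,\\
[\nabla^2h]'_1+[\nabla Y]'_1\le\frac Nk(1+ke^{-s/2}).
\end{gather*}

\begin{lemma}\label{err}
We have $\|\Phi_0\|\prec k^{-1}$. If $z,z'$ are pairs $(h,Y)$ of norm at most $k^{-1/2}$, then
$$\|Q(z)-Q(z')\|\prec k^{9/10}(\|z\|+\|z'\|)\|z-z'\| .$$
\end{lemma}

\begin{proof}
On $r\le1$ we have $\Phi_0=-2\Ric(\tilde g)+\ep^2(\tilde g-L_{X_0}\tilde g)$. On $|x|\le\frac14$ we have $V+H=2V_*$ and $V-H=2v_0$, and $\nabla V_*=O(|x|)$ by symmetry. So \eqref{ric} gives
\begin{equation}\label{ricsmall}
[\Ric(\tilde g)]_1\prec m/\rho
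\end{equation}
for $m\le|x|\le\frac14$. The bound \eqref{ricsmall} also holds for $|x|\le m$, where $\tilde g$ differs by $O_\prec(\rho^2)$ from the Taub--NUT metric with potential $V_*(0)+v_0$. It holds for $\frac14\le|x|\le\frac12$, where $\tilde g-g_H=O(m)$. Elsewhere $\Ric(\tilde g)=0$. Moreover $\tilde g-L_{X_0}\tilde g=O(\la x\ra^{-2})$. On $1\le r\le2$ both interpolated structures are within $O(k^{-2})$ of the Gaussian soliton. On $r\ge2$ we have $\Phi_0=0$. This proves the first claim.

Suppose $\|z\|\le N$. The form of $Q$ gives $[Q]_1\prec N^2\rho^{-2}\la x\ra^{-2}$ on $r\le4$, and $[Q]'_1\prec N^2k^{-2}(1+ke^{-s/2})$ on $r\ge3$. Differences are estimated in the same way.
\end{proof}

\section{The linearized equation}

We invert $\cal L$ on four model spaces and then combine the inverses.

\subsection*{The polygon}
Consider the Gibbons--Hawking space with potential $V_*$. Let $F=\frac m2\sum_{j\ge1}|x-x_j|$, so that $\Delta_0F=2V_*$, and let $\Theta$ be given by \eqref{Theta}. We have $|\nabla_0^2F|\le CV_*$. On the Voronoi cell of $x_j$,
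$$\nabla_0F=c_nx_j+O(m+q\log k),\qquad c_n=\frac m4\sum_{i\ge1}|x_i-x_j|\to\frac1\pi .$$
Hence
\begin{equation}\label{uT}
u^\Theta=c_n\,x_j\otimes d(1/V_*)+O_\prec(1)\quad\text{on this cell, for }|x|\le3,
\end{equation}
while $u^\Theta=O(|x|^{-2})$ for $|x|\ge3$. In particular $|\Theta|\prec(m+q)^{-1}$, and $k\prec|\Theta|$ on $m/2\le q\le m$. Define $Z=k\,\chi(q/m)\,\Theta$. Then
\begin{equation}\label{Z}
\rho^2[Z]_1\prec1,\qquad k\prec\int\la Z,\Theta\ra .
\end{equation}

\begin{lemma}\label{hardy}
Let $u$ correspond to a smooth, compactly supported, trace-free tensor on this space. Then there is $\tau\in\R$ such that
$$\int q^{-2}|u-\tau u^\Theta|^2\,d^3x\prec\cal E(u).$$
\end{lemma}

\begin{proof}
In this proof we write $V$ for $V_*$, $\|\cdot\|$ for the norm of $L^2(\R^3)$, and $e=\cal E(u)^{1/2}$. For $w\in\dot H^1(\R^3)$ we have
\begin{equation}\label{H0}
\|w/q\|\prec\|\nabla w\| .
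\end{equation}
Indeed, with the weight $(q+m)^{-1}$ on $|x|\le3$, this holds because the square of that weight has Newtonian potential $O_\prec(1)$, by \eqref{ints}. The usual Hardy inequality then deals with the balls $q\le m$ and with the region $|x|\ge3$.

Decompose $u=w+dp$, where $p$ is $\R^3$-valued, continuous and decaying, and $\div w=0$. Then $\|\nabla w\|=\|du\|\le e$, so $\|w/q\|\prec e$. The function
$$\sigma=\Delta_0p+2\nabla\log V\cdot\nabla p=V^{-2}\div(V^2u)-2\nabla\log V\cdot w$$
therefore satisfies $\|\sigma\|\prec e$. By equivariance $p(x_j)=ax_j$ for a single number $a$. The function $P=Vp-a\sum_jx_jv_j$ decays and solves $\Delta_0P=V\sigma$ on all of $\R^3$. Since $\sum_j x_jv_j=xV-\nabla_0F$, we get
\begin{equation}\label{dec}
u=w+d(P/V)-a\,u^\Theta .
\end{equation}

Put $m'=m/(\log k)^2$. Write $P=P_1+P_2$, where $P_1$ and $P_2$ are the potentials of the parts of $V\sigma$ on $q\ge m'$ and on $q<m'$. We first work on $q\ge2m'$.

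By symmetry, $\sigma$ has $L^2$ norm $O_\prec(m^{1/2}e)$ on each ball $|x-x_j|<m'$. So $V|\sigma|$ has integral $O_\prec(m^2e)$ there. It follows that $|P_2|+q|\nabla P_2|\prec meV$, and thus $|d(P_2/V)|\prec me/q$. Since $\int_{q\ge2m'}q^{-4}\prec k^2$, the function $q^{-1}d(P_2/V)$ has $L^2$ norm $O_\prec(e)$.

Next, $\|\la x\ra\Delta_0P_1\|\prec e$. By the standard estimates and \eqref{H0},
$$\|P_1/|x|\|+\|\nabla P_1\|+\|\nabla^2P_1\|+\sup|P_1|+\|\nabla P_1/q\|\prec e .$$
This controls $q^{-1}d(P_1/V)$ on $|x|\ge3$. On the part of the cell of $x_j$ with $|x|\le3$, write
$$d(P_1/V)=V^{-1}dP_1+(P_1-P_1(x_j))\otimes d(1/V)+P_1(x_j)\otimes d(1/V).$$
This set is convex. The one-dimensional Hardy inequality along rays from $x_j$ gives $\|(P_1-P_1(x_j))/q^2\|\le2\|\nabla P_1/q\|$ on it. As $|d(1/V)|\le C/q$, the first two terms, divided by $q$, have total $L^2$ norm $O_\prec(e)$. By equivariance $P_1(x_j)=a'x_j$ with $|a'|\prec e$. By \eqref{uT}, the third term is $(a'/c_n)u^\Theta+O_\prec(e)$. Also $1/q$ has $L^2$ norm $O_\prec(1)$ on $|x|\le3$, and so does $u^\Theta/q$ on $|x|\ge3$. With $\tau=a'/c_n-a$, \eqref{dec} now gives the claim on $q\ge2m'$.

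On $|x-x_j|\le4m'$ we have $V=v_j(1+O(1/\log k))$. After rescaling, this region is close to a ball in $\R^4$, and $q^{-2}d^3x$ is comparable to the weight in the four-dimensional Hardy inequality. Apply that inequality and the Weitzenb\"ock formula to the anti-self-dual forms corresponding to $\chi(q/2m')(u-\tau u^\Theta)$. The curvature term can be absorbed, and the forms corresponding to $u^\Theta$ are closed. So the remaining integral is bounded by $Ce^2$ plus $C$ times the integral over $2m'\le q\le4m'$.
\end{proof}

\begin{lemma}\label{poly}
Let $E$ be supported in $k^{-1/2}\le|x|\le2k^{1/2}$, with $\la x\ra\rho^2[E]_1\le1$. On the Gibbons--Hawking space of $V_*$ there are $h$ and $\lambda\in\R$, linear in $E$, such that
$$\Delta_Lh=E+\lambda Z,\qquad|\lambda|\prec1,\qquad\la x\ra[h]_3\prec1 .$$
\end{lemma}

\begin{proof}
The trace equation is solved by the Newtonian potential of $V_*\tr E$, which is $O_\prec(1/\la x\ra)$ by \eqref{ints}. So assume $E$ is trace-free. Choose $\lambda$ so that $E'=E+\lambda Z$ is orthogonal to $\Theta$. Then $|\lambda|\prec1$ by \eqref{ints} and \eqref{Z}.

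For a test tensor $h'$ we have $\int\la E',h'\ra=\int\la E',h'-\tau\Theta\ra$. The function $qV_*E'$ has $L^2$ norm $O_\prec(1)$ on $|x|\ge\frac12$, and so does $|x|E'$ on $|x|\le\frac12$. On the latter set the curvature is bounded. So Lemma \ref{hardy} also bounds the $H^1$ norm of $h'-\tau\Theta$ there, and hence the $L^2$ norm of $(h'-\tau\Theta)/|x|$. Consequently $|\int\la E',h'\ra|\prec\cal E(u')^{1/2}$, where $u'$ corresponds to $h'$. The Riesz representation theorem and Lemma \ref{hardy} give a solution $h$ with $\int q^{-2}|h|^2d^3x\prec1$. We take the one that minimizes this integral modulo $\Theta$.

Consider a ball of radius $\rho$ centred over $\frac12\le|x|\le3$. The mean of $|h|^2$ on it is $O_\prec(\rho^{-1}\int q^{-2}|h|^2d^3x)$, where the integral is over the projection of the ball. Up to powers of $\log k$, this projection has at least $1/\rho$ disjoint images under $G$. So the mean is $O_\prec(1)$, and the local elliptic estimate gives $|h|\prec1$.

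On $|x|\le\frac12$ the same bound follows from Kato's inequality
$$\Delta_0|h|\ge-V_*\big(|E'|+C|\Rm||h|\big)$$
and \eqref{ints}. On $|x|\ge3$ the local estimate first gives $|h|\prec|x|^{-1/2}$. Since $|\Rm|\le C|x|^{-3}$ there, Kato's inequality and the maximum principle improve this to $|h|\prec|x|^{-1}$. Schauder estimates finish the proof.
\end{proof}

\subsection*{The opposite centre}

\begin{lemma}\label{nut}
Consider the Taub--NUT metric \eqref{ans} with $V=V_*(0)+v_0$ and $H=-v_0$. Let $E$ be supported in $|x|\le2k^{-1/2}$, with $\rho^2[E]_1\le1$. Then $\Delta_Lh=E$ has a solution, linear in $E$, with $[h]_3\prec\min\{1,k^{-1/2}/|x|\}$ on $|x|\le1$.
\end{lemma}

\begin{proof}
After scaling, this is a fixed manifold. On $\theta$-invariant tensors, $\Delta_L$ is formally self-adjoint and asymptotic to a multiple of the Laplacian of $\R^3$. By \cite{LM}, for $0<\nu<1$ it is Fredholm of index zero from the H\"older space of tensors decaying like $|x|^{-\nu}$ to that of tensors decaying like $|x|^{-\nu-2}$. Elements of its kernel are $O(|x|^{-1})$.

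Such an element is trace-free by the maximum principle. After reversing the orientation we may use \eqref{energy}, and integration by parts gives $\cal E(u)=0$. Thus $u_i=dp_i$, where $Vp_i$ is harmonic, has at most a simple pole, and grows sublinearly. Hence $u_i=a_i\,d(1/V)$ for constants $a_i$. Since $G$ fixes no nonzero vector, the invariant kernel is zero. So $\Delta_L$ is invertible on invariant tensors, and the inverse does not depend on $\nu$. Taking $\nu$ close to $0$ and close to $1$ gives the two bounds.
\end{proof}

\subsection*{The Gaussian soliton}
Invariant tensors on the cone lift to $\R^4$, where $\cal L=\Delta-\frac12r\partial_r$ acts on Cartesian components. Here the symbols $[\cdot]_j$ denote norms in the Euclidean metric, at scale $r/\log k$.

\begin{lemma}\label{gauss}
In each of the following cases there are $h$ and $a\in\R$, linear in $E$, with $\cal Lh=E-ag$ and $|a|\prec1$.

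\smallskip
{\rm(i)} $E$ is supported in $k^{-1/4}\le r\le4$ and $r^4[E]_1\le1$. Then $[h]_3\prec\min\{r^{-2},k^{1/2}\}$ for $r\le6$, and $|\nabla^jh|\prec r^{-j}$ for $5\le r\le k$ and every $j\ge0$.

\smallskip
{\rm(ii)} $E$ is supported in $r\ge3$ and $[E]'_1\le1$. Then $[h]'_3\prec1$ for $r\le3\sqrt k$.
\end{lemma}

\begin{proof}
The mean of $E$ with respect to the measure $e^{-r^2/4}$ is a constant invariant tensor, hence of the form $ag$. Let $\Gamma_\nu$ be the heat kernel of $\R^4$ at time $\nu$. Mehler's formula gives the solution
$$h(z)=-\int_0^\infty\big((\Gamma_{1-e^{-y}}*E)(e^{-y/2}z)-ag\big)\,dy .$$
For $y\ge1$ the integrand is bounded by $C\min\{1,(1+|z|)e^{-y/2}\}$, multiplied by $\|E\|_{L^1}\prec1$ in case (i) and by $\sup|E|$ in case (ii). With Schauder estimates this proves (ii).

In case (i), for $|z|\le 7$, the integral of the kernel over $y\le1$ is at most $C|z-z'|^{-2}$. This gives the first bound. For $|z|\ge5$, either $e^{-y/2}z$ stays away from the support of $E$, or $y\ge c$. So the $j$-th derivative of the convolution term is at most $C_je^{-jy/2}\exp(-ce^{-y}|z|^2)\|E\|_{L^1}$. Integrating in $y$ gives the second bound.
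\end{proof}

\subsection*{The cap}
We now work with \eqref{cap} on $s\le b/4$. Let $\zeta=\chi(16s/b)$ and $T=\zeta\Ric/k$.

\begin{lemma}\label{caplem}
Assume \eqref{nonres}. Let $S$ be supported in $s\le(\log k)^2$, with $[S]'_1\le e^{-s/2}$. Then $\cal Lh=S$ has a unique solution with $h=0$ at $s=b/4$, and the following hold on $s\le b/5$.

\smallskip
{\rm(i)} $[h]'_3\prec k^{17/20}e^{-s/2}$.

\smallskip
{\rm(ii)} Suppose that every iterated derivative of $S$ under the action of $SO(3)$ is $O_\prec(e^{-s/2})$. Then $h=\psi T+h^\perp$, where $\psi$ is a function on $\mathbb S^2$, $\|\psi\|_{C^j}\prec1$ for every $j$, and $[h^\perp]'_3\prec k^{-1}e^{-s/2}$.
\end{lemma}

\begin{proof}
The operator $\cal L$ is self-adjoint for the measure $e^{-f}dv$, which is proportional to $(\mu/b)e^s\,ds\,dA_{\mathbb S^2}$. Let $\|\cdot\|$ be the $L^2$ norm for the latter measure. Write $h=\psi T+h^\perp$, with $h^\perp$ orthogonal to $T$ on each disc. Both $\cal L$ and this splitting commute with $SO(3)$. We use a subscript $l$ for the component in the representation of dimension $2l+1$, and we estimate all $\theta$-invariant tensors.

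{\bf Step 1: the discs.} Use frames that are parallel along the radii of the discs. Let $w$ be the component of $h$ along $g_v/\sqrt2$. Then $\la\Rm h,h\ra\le Kw^2+C|h|^2$. Put $\omega=(\mu/b)^2-e^{-s}$, which is uniformly comparable to $1-e^{-s}$. Dropping the derivative in the circle direction, we get
\begin{equation}\label{form}
-\la\cal Lh,h\ra\ge\|\nabla_{\rm hor}h\|^2+\frac b2\iint\big(\omega e^s|\partial_sh|^2-w^2\big)\,ds\,dA-C\|h\|^2 .
\end{equation}
Integration by parts gives, for each component $w'$ of $h$ and for $w$ respectively,
\begin{align*}
\int e^s(w')^2\,ds&\le4\int(e^s-1)(\partial_sw')^2\,ds,\\
\int\big(\omega e^s(\partial_sw)^2-w^2\big)ds&=\int\omega e^{-s}\big(\partial_s(e^sw)\big)^2ds-\frac4b\int\frac\mu be^sw^2\,ds .
\end{align*}
So the last two terms of \eqref{form} together are at least $-C\|h\|^2$. By the Poincar\'e inequality for the measure $e^{-s}ds$, the first integral on the right of the second line controls the distance from $w$ to the multiples of $e^{-s}$. By \eqref{capric}, $\|T-\frac12e^{-s}g_v\|\to0$. Hence
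\begin{equation}\label{coer}
-\la\cal Lh^\perp,h^\perp\ra\ge ck\|h^\perp\|^2 .
\end{equation}

{\bf Step 2: the sphere.} A horizontal covariant derivative equals $\sqrt{2/\mu}$ times the covariant derivative of the components on $\mathbb S^2$, up to $O(k^{-1/2})|h|$. So $\|\nabla_{\rm hor}h_l\|^2\ge(cl^2-C)k^{-1}\|h_l\|^2$. For a large constant $C_0$ and $l\ge C_0\sqrt k$, \eqref{form} therefore gives $\|h_l\|\le Ckl^{-2}\|S_l\|$.

Let $l\le C_0\sqrt k$. By \eqref{ids},
$$\cal L(\psi_l\Ric)=\Big(1-\frac{2l(l+1)}\mu\Big)\psi_l\Ric+2\nabla_{\nabla\psi_l}\Ric .$$
The last term is pointwise orthogonal to $\Ric$, and is bounded by $Ck^{-1}|\nabla_{\mathbb S^2}\psi_l||\Ric|$. Also $2/\mu=1/k+O((1+s)/k^2)$, and the effect of $\zeta$ is exponentially small. Pair the equation with $h^\perp_l$ and with $\psi_lT$, and use \eqref{coer}. We get
\begin{align*}
ck\|h_l^\perp\|&\le\|S_l\|+Ck^{-1/2}\|\psi_l\|,\\
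|1-l(l+1)/k|\,\|\psi_l\|&\le C\|S_l\|+Ck^{-1}\|\psi_l\|+Ck^{-1/2}\|h_l^\perp\| .
\end{align*}
By \eqref{nonres}, $|1-l(l+1)/k|\ge k^{-3/5}$. Therefore
\begin{equation}\label{modes}
\|h_l\|\le\frac{C\|S_l\|}{|1-l(l+1)/k|}\ \text{ for all }l,\qquad\|h_l^\perp\|\le\frac Ck\|S_l\|\ \text{ for }l\le\tfrac12\sqrt k .
\end{equation}
In particular the Dirichlet problem is uniquely solvable.

{\bf Step 3: pointwise bounds.} On every disc, the norm of $h_l$ in $L^2(e^sds)$ is at most $C(2l+1)^{1/2}\|h_l\|$. By \eqref{nonres},
$$\sum_l\frac{(2l+1)k^2}{(k-l(l+1))^2}\le Ck^{17/10}.$$
Since $\|S\|\prec1$, the norm of $h$ in $L^2(e^sds)$ is $O_\prec(k^{17/20})$ on every disc. So the mean of $|h|^2$ on a ball of radius $k^{-1/2}$ is $O_\prec(k^{17/10}e^{-s})$. The local elliptic estimate gives (i).

In case (ii), $\|S_l\|\prec(1+l)^{-j}$ for every $j$. By \eqref{modes}, $\|\psi_l\|+k\|h_l^\perp\|\le C(1+l)^4\|S_l\|$ for all $l$. This bounds $\psi$. It also shows that $h^\perp$ has norm $O_\prec(k^{-1})$ on every disc. Finally $[\cal Lh^\perp]'_1=[S-\cal L(\psi T)]'_1\prec e^{-s/2}$, and the local estimate applies again.
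\end{proof}

We now combine the four lemmas. We regard $Z$ as a tensor on $M$.

\begin{proposition}\label{inv}
Assume \eqref{nonres}. There is a linear map taking a source $E$ to a pair $(h,Y)$, a number $\lambda$ and a source $E^\flat$, such that $Y$ is smooth and
\begin{gather*}
\cal Lh-L_Yg_0-\lambda Z=E_c+E_o+E_c^\flat+E_o^\flat,\\
\|(h,Y)\|+|\lambda|\prec\|E\|,\qquad\|E^\flat\|\prec k^{-1/4}\|E\| .
\end{gather*}
\end{proposition}

\begin{proof}
Let $\|E\|=1$. We call an error {\it negligible} if its norm is $O_\prec(k^{-1/4})$. All such errors are put into $E^\flat$. In Steps 1 and 2 we work in the scale of $\tilde g$. There $\cal Lh=\Delta_L\tilde h+\ep^2(\tilde h-L_{X_0}\tilde h)$, with $\tilde h=\ep^{-2}h$.

{\bf Step 1.} Let $\beta$ be a cutoff equal to $1$ on $2k^{-1/2}\le|x|\le k^{1/2}$ and supported in $k^{-1/2}\le|x|\le2k^{1/2}$. Apply Lemma \ref{poly} to $\beta E_c$, and multiply the solution by $\beta$. On the support of $\beta$, the model and $\tilde g$ differ by $O_\prec(k^{-1/2})$, and $\ep^2\rho^2\le Ck^{-1/2}$. So, up to a negligible error, what is left of $E_c$ is $E'+E''$. Here $E'$ is supported in $|x|\le2k^{-1/2}$ and $E''$ in $|x|\ge k^{1/2}$, and both have norm $O_\prec(1)$.

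{\bf Step 2.} Apply Lemma \ref{nut} to $E'$, and multiply the solution by $\chi(k^{1/4}|x|)$. The solution is $O_\prec(k^{-1/4})$ where the cutoff varies. On the support of the cutoff the metrics differ by $O_\prec(k^{-1/2})$. So the error is negligible.

{\bf Step 3.} In the metric $g_0$ we have $E''=O_\prec(k^{-1}r^{-4})$. Apply Lemma \ref{gauss}(i) to $E''$. Apply Lemma \ref{gauss}(ii) to $(1-\chi(s/(2\log k)))E_o$, which is $O_\prec(k^{-29/10})$. Multiply both solutions by $(1-\chi(k^{-1/4}|x|))(1-\chi(s))$. For each of the two constants $a$, add $-aX_0$ to $Y$; note that $L_{X_0}g=g$ on the Gaussian soliton. The resulting pair has norm $O_\prec(1)$. For the second solution on $r\le5$ this uses $k^{7/4}k^{-29/10}\le k^{-1}$.

Where $|x|\sim k^{1/4}$, the solutions are $O_\prec(k^{-1/2})$, while the weight is $\la x\ra\sim k^{1/4}$. So the inner cutoff causes a negligible error. The difference between $g_0$ and the cone is negligible on $|x|\ge k^{1/4}$, $r\le2$, where it is $O(|x|^{-2})$. It is also negligible on $r\ge2$, $s\ge\frac12(\log k)^2$, where it is smaller than every power of $1/k$. The terms $aL_{X_0}g_0$ on $|x|\le2k^{1/4}$ are negligible as well.

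Near the cap, $\bar g$ and the cone differ by $O(e^{-s})$ on $s\ge1$, at scale $k^{-1/2}$. Also $L_{X_0}\bar g-\bar g=-2\Ric=O(ke^{-s})$. So it remains to solve for two tensors $S$ and $S'$ supported in $s\le(\log k)^2$. The tensor $S$ comes from the first solution. It is $O_\prec(e^{-s})$, together with all its derivatives under $SO(3)$. The tensor $S'$ comes from the second solution and the rest of $E_o$, and $[S']'_1\prec k^{-19/10}e^{-s/2}$.

{\bf Step 4.} By Lemma \ref{caplem}(i), the solution for $S'$ is $O_\prec(k^{-21/20}e^{-s/2})$. By Lemma \ref{caplem}(ii), the solution for $S$ is $\psi T+h^\perp$ with $h^\perp=O_\prec(k^{-1}e^{-s/2})$. We multiply the first solution and $h^\perp$ by $\zeta$. This causes an exponentially small error, and the products have norm $O_\prec(1)$.

The term $\psi T$ is too large for our norm, but it is essentially a displacement of the cap. Put $\hat\psi=\psi\zeta/k$ and $U=\hat\psi\nabla f$. By \eqref{sol},
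$$\psi T=\hat h-\tfrac12L_U\bar g,\qquad\hat h=\tfrac12\big(\hat\psi\,\bar g+d\hat\psi\otimes df+df\otimes d\hat\psi\big).$$
By \eqref{ids}, $\cal L(\psi T)=\cal L\hat h-L_{\hat Y}\bar g$, where
$$\hat Y=\tfrac12(\Delta_f\hat\psi)\nabla f+\nabla^2f(\nabla\hat\psi).$$
On the support of $\zeta$ we have $r\sim\sqrt k$, $|df|\le C\sqrt k$, $|d\hat\psi|\prec k^{-3/2}$ and $|\Delta_f\hat\psi|\prec k^{-1}$. Moreover $\nabla^2f=\frac12\bar g+O(ke^{-s})$. These bounds and their derivatives give $\|(\hat h,\hat Y)\|\prec1$. We use $(\hat h,\hat Y)$ in place of $\psi T$.
\end{proof}

\section{The proof of Theorem 1.1 and Corollary 1.1}

Throughout this section $k$ is large and satisfies \eqref{nonres}. We first solve the equation up to a multiple of $Z$.

\begin{proposition}\label{fix}
For every $t\in[1,9]$ there are $(h,Y)$ and $\lambda(t)$ such that
\begin{equation}\label{red}
\Phi(h,Y)=\lambda(t)Z,\qquad\|(h,Y)\|\prec k^{-1}.
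\end{equation}
The function $\lambda(t)$ is continuous.
\end{proposition}

\begin{proof}
Let $(h,Y,\lambda,E^\flat)$ be given by Proposition \ref{inv}. By \eqref{exp}, it suffices to solve $E=-\Phi_0-Q(h,Y)-E^\flat$. On the ball $\|E\|\le k^{-19/20}$, the right side has Lipschitz constant $O_\prec(k^{-1/20})$, by Lemma \ref{err} and Proposition \ref{inv}. It maps this ball to itself. So it has a unique fixed point there, and $\|E\|\le2\|\Phi_0\|\prec k^{-1}$.

For fixed $k$, identify the manifolds for different $t$ by diffeomorphisms depending smoothly on $t$. All cutoffs and solution operators then depend continuously on $t$, in a slightly weaker H\"older norm. If $t_i\to t$, a subsequence of the fixed points converges in that norm to a fixed point for $t$ in the same ball. Uniqueness gives the continuity of $\lambda$.
\end{proof}

It remains to find $t$ with $\lambda(t)=0$. We work in the scale of $\tilde g$. From now on $h$ stands for $\ep^{-2}h$ and $g=\tilde g+h$, so that $[h]_3\prec k^{-1}\la x\ra^{-1}$.

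On $|x|\ge k^{-1/4}$ the potential $H$ is positive. Let $\Theta_H$ be the tensor \eqref{Theta} for the metric $g_H$ and the function $F_H=F-\frac m2|x|$. It satisfies the same bounds as $\Theta$, and $k\prec\int\la Z,\Theta_H\ra$. Let $\beta$ be a cutoff equal to $1$ on $2k^{-1/4}\le|x|\le k^{1/4}$ and supported in $k^{-1/4}\le|x|\le2k^{1/4}$. We pair \eqref{red} with $\beta\Theta_H$, using the metric $g_H$.

\begin{lemma}\label{lead}
As $k\to\infty$, uniformly in $t$,
$$\int\la\Phi_0+\cal Lh-L_Yg_0,\ \beta\Theta_H\ra=\frac{2\pi}k\big(4-t+o(1)\big).$$
\end{lemma}

\begin{proof}
{\it The linear terms.} Since $\Delta_L\Theta_H=0$, the integral of $\la\Delta_Lh,\beta\Theta_H\ra$ comes only from derivatives of $\beta$. It is $O_\prec(k^{-5/4})$. We have $\tilde g-g_H=O(m/|x|)$ on $|x|\le\frac12$, and $\tilde g=g_H$ elsewhere. So the difference between the two Laplacians contributes $O_\prec(k^{-2})$. The same is true of $\ep^2(h-L_{X_0}h)$ and of $L_Yg_0$.

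{\it The Ricci term.} It is supported in $|x|\le\frac12$. By \eqref{ricsmall} we may replace $\beta$ by the characteristic function of $|x|\ge k^{-1/4}$, with an error $o(m)$. We have $\tilde g-g_H=\gamma+O(m^2/|x|^2)$, where
$$\gamma=\frac{V-H}H\,I,\qquad I=\sum_{i=1}^3e^i\otimes e^i-e^0\otimes e^0,$$
and $V-H=m/|x|$ near the origin. Hence
$$\Ric(\tilde g)=-\tfrac12\Delta_L\gamma+\tfrac12L_Bg_H+O(m^2|x|^{-4}),\qquad B=\div\gamma-\tfrac12\nabla\tr\gamma .$$
The terms of order $m/|x|^2$ in $B$ cancel, so $B=O(m/|x|)$. Now integrate by parts, using $\Delta_L\Theta_H=0$ and $\div\Theta_H=0$. Up to $o(m)$, the only boundary term on $|x|=k^{-1/4}$ is the one containing the normal derivative of $m/|x|$. On this sphere $H=\frac12+o(1)$. Moreover $\nabla^2F_H(e_0,e_0)=-\frac12\la\nabla F_H,\nabla\log H\ra=o(1)$, so $\la I,\Theta_H\ra=-2\Theta_H(e_0,e_0)=1+o(1)$. Therefore
$$\int\la\Ric(\tilde g),\beta\Theta_H\ra=-\frac12\cdot\frac{4\pi m}{1/2}\,(1+o(1))=-4\pi m\,(1+o(1)).$$

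{\it The soliton term.} As $\Theta_H$ is trace-free, the term $\ep^2\tilde g$ contributes $O(k^{-2})$. As it is divergence-free,
$$\int\la L_{X_0}\tilde g,\beta\Theta_H\ra=-2\int\Theta_H(X_0,\nabla\beta).$$
This is twice the flux of $\Theta_H(X_0,\cdot)$ through large spheres. There $X_0$ agrees with $\nabla F_H$ up to a relative error $O(|x|^{-2})$, and
$$\Theta_H(\nabla F_H,\cdot)=\tfrac12d\big(|\nabla F_H|^2-F_H\big).$$
We have $F_H=\frac12|x|+O(|x|^{-1})$. The means of $F_H$ and $H$ over the sphere $|x|=R$ are $\frac R2+\frac{nm}{6R}$ and $\frac1{2R}$. So the mean of $|\nabla F_H|^2-F_H=H^{-1}|\nabla_0F_H|^2-F_H$ is $-\frac{nm}{2R}+O(R^{-3})$. The flux is therefore
\begin{equation}\label{flux}
\frac12\cdot4\pi R^2\cdot\frac{nm}{2R^2}+o(1)=\pi+o(1).
\end{equation}
Altogether, $\Phi_0=-2\Ric(\tilde g)+\ep^2(\tilde g-L_{X_0}\tilde g)$ contributes $8\pi m-2\pi\ep^2+o(m)$.
\end{proof}

Since $\Theta_H$ is large near the polygon, the direct estimate of the quadratic term gives only $O_\prec(k^{-1})$. This is as large as the main term. The Bianchi identity gives an improvement.

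\begin{lemma}\label{quad}
We have $\int\la Q(h,Y),\beta\Theta_H\ra=O_\prec(k^{-2})$.
\end{lemma}

\begin{proof}
We know that $[Q]_1\prec k^{-2}\rho^{-2}\la x\ra^{-2}$. By \eqref{ints} the integral is $O_\prec(k^{-1})$. So \eqref{red} and Lemma \ref{lead} give $|\lambda|\prec k^{-2}$.

Let $\beta_1$ be a cutoff equal to $1$ within distance $\frac1{16}$ of the unit circle, and to $0$ beyond distance $\frac18$. The integral against $(\beta-\beta_1)\Theta_H$ is $O_\prec(k^{-2})$, so we only need to consider $\beta_1\Theta_H$. Over $\cal T$ the metric $\tilde g=g_H$ is Ricci-flat and $X_0=Y=0$. There \eqref{red} reads
\begin{equation}\label{tube}
-2\Ric(g)-L_Wg+\ep^2g=\lambda Z,\qquad\text{that is,}\qquad\Delta_Lh=\lambda Z-\ep^2g-Q .
\end{equation}

Write $W=W_1+W_2$, where $W_1=-\div h+\frac12\nabla\tr h$ is the linear part. Apply $-\div+\frac12\nabla\tr$ to the second form of \eqref{tube}. This operator intertwines $\Delta_L$ with the rough Laplacian and annihilates $\tilde g$. Hence $|\Delta W_1|\prec k^{-2}\rho^{-3}$. On $\partial\cal T$ we have $|W_1|\prec k^{-1}$. Kato's inequality, the maximum principle and the last bound in \eqref{ints} give $|W_1|\prec k^{-1}$ on $\cal T$. Also $[W_2]_1\prec k^{-2}\rho^{-1}$, and $\rho^{-1}\prec k$. By the interior gradient estimate and \eqref{tube}, on the support of $\beta_1$,
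\begin{equation}\label{gain}
|W|\prec k^{-1},\qquad|\nabla W|+|\Ric(g)|\prec k^{-1}\rho^{-1}.
\end{equation}

Let $\cal R$ be $\Ric(g)$ minus its linearization in $h$. Then
$$Q=-2\cal R-L_{W_2}\tilde g-L_Wh .$$
The second term contributes $2\int\Theta_H(W_2,\nabla\beta_1)=O_\prec(k^{-2})$. The third is $O_\prec(k^{-2}\rho^{-1})$ by \eqref{gain}. So it contributes $O_\prec(k^{-2})$ by \eqref{ints}.

For the first term, put $U=\beta_1\nabla F_H$. Then $|U|\prec1$ and $|\nabla U|\prec\rho^{-1}$, and $\frac12L_U\tilde g=\beta_1\Theta_H+O_\prec(1)$. By the Bianchi identity, the Einstein tensor of $g$ is orthogonal to $L_Ug$ in $L^2(g)$. Likewise its linearization is orthogonal to $L_U\tilde g$ in $L^2(\tilde g)$. Subtracting these identities and using \eqref{gain}, we get
$$\Big|\int\big\la\cal R-\tfrac12(\tr\cal R)\tilde g,\ L_U\tilde g\big\ra\Big|\le C\int|\Ric(g)|\big(|h||\nabla U|+|\nabla h||U|\big)\prec k^{-2}.$$
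Since $\int_{\cal T}|\cal R|\prec k^{-2}$ and $\Theta_H$ is trace-free, it follows that $\int\la\cal R,\beta_1\Theta_H\ra=O_\prec(k^{-2})$.
\end{proof}

\medskip
\noindent{\bf Conclusion of the proof of Theorem 1.1}: By \eqref{red} and Lemmas \ref{lead} and \ref{quad},
$$\lambda(t)\int\la Z,\Theta_H\ra=\frac{2\pi}k\big(4-t+o(1)\big).$$
The integral on the left is positive. So $\lambda(1)>0>\lambda(9)$ for large $k$, and $\lambda(t)=0$ for some $t$.

Return to the original scale. For this $t$, the metric $g=g_0+h$ solves the quasilinear elliptic system $\Phi(h,Y)=0$, whose coefficients are smooth. Hence $g$ is smooth and
$$\Ric(g)+\tfrac12L_{X_0+Y+W}\,g=\tfrac12g .$$
By Perelman's theorem \cite{P}, $g$ satisfies \eqref{sol} for some $f$. By Lemma \ref{top}, the manifold is $M_k$.

On $r\ge3$ we have $[h]'_3\prec k^{-2}$. The metric $\bar g$ has radial length at least $c\sqrt k$. By \eqref{capric}, its scalar curvature at $s=0$ is $k+O(1)$. This gives the bounds on the diameter and on the scalar curvature. \qed

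\medskip
\noindent{\bf Proof of Corollary 1.1}: Take $k>8$ as in Theorem \ref{main}. Then $\chi(M_k)=k+4$ and $|\tau(M_k)|=k$. So \eqref{HT} fails, and $M_k$ has no Einstein metric \cite{Bes}.

Ricci solitons are real analytic and $M_k$ is simply connected. So a local K\"ahler structure or a local product structure would extend globally. In the first case $M_k$ would be a del Pezzo surface, so that $b_2\le9$. In the second case it would be $\mathbb S^2\times\mathbb S^2$. Both are impossible, since $b_2(M_k)=k+2$. Finally, a compact Bach-flat shrinking soliton is Einstein by \cite[Theorem 1.1]{CC}. \qed

\begin{thebibliography}{99}

\bibitem{Bes} Besse, A., {\it Einstein Manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem{Biq} Biquard, O., {\it D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. {\bf192} (2013), 197--252.

\bibitem{BH} Biquard, O. and Hein, H.-J., {\it The renormalized volume of a 4-dimensional Ricci-flat ALE space}, J. Differential Geom. {\bf123} (2023).

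\bibitem{BK} Brendle, S. and Kapouleas, N., {\it Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. {\bf70} (2017), 1366--1401.

\bibitem{BL} Broder, K. and Lafuente, R., {\it $T^2$-invariant Einstein metrics on closed 4-manifolds}, arXiv:2610.18219.

\bibitem{BW} Buttsworth, T. and Wood, H., {\it A compact non-K\"ahler shrinking Ricci soliton}, arXiv:2611.20552.

\bibitem{Cao96} Cao, H.-D., {\it Existence of gradient K\"ahler--Ricci solitons}, Elliptic and Parabolic Methods in Geometry, A K Peters, 1996, 1--16.

\bibitem{Cao10} Cao, H.-D., {\it Recent progress on Ricci solitons}, Adv. Lect. Math. {\bf11}, Int. Press, 2010, 1--38.

\bibitem{CC} Cao, H.-D. and Chen, Q., {\it On Bach-flat gradient shrinking Ricci solitons}, Duke Math. J. {\bf162} (2013), 1149--1169.

\bibitem{CRZ} Cheng, X., Ribeiro Jr., E. and Zhou, D., {\it On Euler characteristic and Hitchin--Thorpe inequality for four-dimensional compact Ricci solitons}, Proc. Amer. Math. Soc. Ser. B {\bf10} (2023), 33--45.

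\bibitem{CS} Chu, A. C.-P. and Stern, D., {\it A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem{Der} Derdzinski, A., {\it Ricci solitons}, Wiad. Mat. {\bf48} (2012), 1--32.

\bibitem{DO} Deruelle, A. and Ozuch, T., {\it Orbifold singularity formation along ancient and immortal Ricci flows}, preprint, 2024.

\bibitem{FIK} Feldman, M., Ilmanen, T. and Knopf, D., {\it Rotationally symmetric shrinking and expanding gradient K\"ahler--Ricci solitons}, J. Differential Geom. {\bf65} (2003), 169--209.

\bibitem{FG} Fern\'andez-L\'opez, M. and Garc\'ia-R\'io, E., {\it Diameter bounds and Hitchin--Thorpe inequalities for compact Ricci solitons}, Q. J. Math. {\bf61} (2010), 319--327.

\bibitem{Fos} Foscolo, L., {\it ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. {\bf112} (2019), 79--120.

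\bibitem{GH} Gibbons, G. W. and Hawking, S. W., {\it Gravitational multi-instantons}, Phys. Lett. B {\bf78} (1978), 430--432.

\bibitem{Koi} Koiso, N., {\it On rotationally symmetric Hamilton's equation for K\"ahler--Einstein metrics}, Adv. Stud. Pure Math. {\bf18-I} (1990), 327--337.

\bibitem{LS} Li, M. and Sun, S., {\it Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem{LM} Lockhart, R. and McOwen, R., {\it Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa {\bf12} (1985), 409--447.

\bibitem{Ma} Ma, L., {\it Remarks on compact shrinking Ricci solitons of dimension four}, C. R. Math. Acad. Sci. Paris {\bf351} (2013), 817--823.

\bibitem{MM} Malchiodi, A. and Montenegro, M., {\it Boundary concentration phenomena for a singularly perturbed elliptic problem}, Comm. Pure Appl. Math. {\bf55} (2002), 1507--1568.

\bibitem{Oz} Ozuch, T., {\it Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

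\bibitem{P} Perelman, G., {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math.DG/0211159.

\bibitem{WZ} Wang, X.-J. and Zhu, X., {\it K\"ahler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. {\bf188} (2004), 87--103.

\end{thebibliography}
\end{document}
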